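\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Main Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{klem}[thm]{Key Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{--}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{null}
\newcommand{\IC}{\mathbb C}
\newcommand{\IF}{\mathbb F}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\lmin}{\lambda_{\min}}

\title{Cohomology of linear groups with coefficients of large weight}
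\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a subgroup of type $FP_\infty$ of a complex semisimple group $G$, and let $V$ run through the irreducible algebraic representations of $G$. We prove that $\dim H^i(\Gamma,V)/\dim V$ approximates an $\ell^2$--Betti number of $\Gamma$, with the sharp error term conjectured by Guerrero S\'anchez and Jaikin-Zapirain, and that a power saving persists for singular highest weights.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G\neq1$ be a simply connected semisimple group over $\IC$ with centre $Z$, and let $\Gamma$ be a subgroup of $G(\IC)$. Every dominant weight $\lambda=\lambda_1\omega_1+\cdots+\lambda_r\omega_r$, written here in terms of the fundamental weights, gives an irreducible representation $V_\lambda$ of $G$ and hence cohomology groups $H^i(\Gamma,V_\lambda)$. We are interested in how these grow with $\lambda$. For an arithmetic group this is the problem of counting cohomological automorphic forms of fixed level and varying weight. Under the usual finiteness conditions on $\Gamma$ there is a trivial bound $O(\dim V_\lambda)$, and one would like to have an asymptotic formula instead.

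Guerrero S\'anchez and Jaikin-Zapirain conjectured such a formula in \cite{GJ24}. The quotient $\dim H^i(\Gamma,V_\lambda)/\dim V_\lambda$ should equal the $\ell^2$--Betti number $b_i^{(2)}(\Gamma,\chi_\lambda)$ up to an error $O(1/\lmin)$, where $\lmin:=\min(\lambda_1,\ldots,\lambda_r)$. Here $\chi_\lambda$ is the character by which $Z$ acts on $V_\lambda$. The twist by $\chi_\lambda$ is recalled in \ref{Def:L2}, and has no effect if $\Gamma\cap Z$ is trivial.

The conjecture is silent about weights on or near a wall of the dominant chamber, for instance about the symmetric powers of the standard representation of $\SL_3$. To include these, let $G_1,G_2,\ldots$ be the simple factors of $G$, let $k_j$ be the largest coordinate of $\lambda$ belonging to $G_j$, and set
$$|\lambda|:=\min_jk_j,\qquad d:=\max_j\dim G_j,\qquad \varepsilon(\lambda):=\min\Big\{\frac1{1+\lmin},\ \frac1{(1+|\lambda|)^{1/d}}\Big\}.$$
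We prove the conjecture in the following stronger form.

\begin{thm*}
Let $i\geq0$ and let $\Gamma$ be a subgroup of $G(\IC)$ of type $FP_{i+1}$ over $\IC$. There is a constant $C$ such that for all dominant weights $\lambda$
$$\bigg|\frac{\dim H^i(\Gamma,V_\lambda)}{\dim V_\lambda}-b_i^{(2)}(\Gamma,\chi_\lambda)\bigg|\leq C\,\varepsilon(\lambda).$$
\end{thm*}

\begin{cor*}
Let $\Gamma$ be an arithmetic subgroup of a $\IQ$--form $\mathbf G$ of $G$, and let $X$ be the symmetric space of $\mathbf G(\IR)$. If $2i\neq\dim X$, or if $\mathbf G(\IR)$ has no discrete series, then $\dim H^i(\Gamma,V_\lambda)=O(\varepsilon(\lambda)\dim V_\lambda)$.
\end{cor*}

\emph{Type $FP_{i+1}$ over $\IC$} means that the trivial $\IC[\Gamma]$--module has a free resolution which is finitely generated in degrees $\leq i+1$. The group $\Gamma$ need not be discrete, Zariski dense or torsion free. Most earlier work concerns products of copies of $\SL_2$. For a Bianchi group and parallel weight $k$, where the trivial bound is $k^2$, Finis, Grunewald and Tirao gained a factor $\log k$ by means of the trace formula (\cite{FGT10}). Calegari and Emerton had used Iwasawa algebras to bound cohomology for growing level (\cite{CE09}), and Marshall carried this over to growing weight, reaching the exponent $5/3+\epsilon$ (\cite{Mar12}). Hu lowered it to $3/2+\epsilon$ (\cite{Hu21}), and Fu obtained the optimal bound $O(k)$ (\cite{Fu24}). Building on Fu's work, Guerrero S\'anchez and Jaikin-Zapirain proved their conjecture when $G$ is a product of copies of $\SL_2$. To our knowledge it has remained open for all other $G$.

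The proof runs as follows. After embedding a finitely generated field into $\IQ_p$, we may regard $\Gamma$ as a subgroup of $G(\IZ_p)$. Some ring theory reduces the theorem to an upper bound for the kernel of a single operator
$$a:V_\lambda\longrightarrow V_\lambda$$
where $a$ is a nonzero $p$--adic measure on a congruence subgroup $H$ of $G(\IZ_p)$. We realise $V_\lambda$ by polynomials on the big cell of a flag variety. The basic observation is that $H$ has \emph{free} orbits on that variety over a suitable extension of $\IQ_p$, and we use it twice. On the orbit of the generic point, polynomials are dense among the continuous functions. It follows that $a$ acts as a nonzero differential operator of infinite order, whose dominant part has order bounded independently of $\lambda$. A solution of $af=0$ is then determined by boundedly many derivatives along a hyperplane, and this gives the error term $1/\lmin$. On a free orbit over a finite extension, a lattice in $V_\lambda$ embeds modulo $p$ into a permutation module of comparable dimension with small stabilisers. This gives the error term $|\lambda|^{-1/d}$.

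\tableofcontents

%=====================================================================
\section{On measures and representations}
%=====================================================================

In this section we describe how a $p$--adic measure acts on $V_\lambda$, and prove two statements to the effect that a nonzero measure acts nontrivially.

\begin{para}\label{Par:Setup}
We denote also by $G$ the split simply connected group scheme over $\IZ$ of the given type. Fix a split maximal torus and a system of positive roots. Let $B$ be the Borel subgroup belonging to the \emph{negative} roots, and let $U$ be the unipotent subgroup belonging to the positive roots $\alpha_1,\ldots,\alpha_N$. We identify $U$ with affine $N$--space by
$$t=(t_1,\ldots,t_N)\longmapsto u(t):=x_{\alpha_1}(t_1)\cdots x_{\alpha_N}(t_N).$$
Multiplication identifies $B\times U$ with an open subscheme of $G$, the big cell.

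Over any field of characteristic zero, $V_\lambda$ is the space of regular functions $f$ on $G$ satisfying $f(bg)=\lambda(b)f(g)$ for $b\in B$, with $G$ acting by right translation. Such a function is determined by the polynomial $f(u(t))$, and in this way we view $V_\lambda$ as a space of polynomials in $t$. We have
$$1\in V_\lambda\qquad\text{and}\qquad V_\lambda\cdot V_\nu\subseteq V_{\lambda+\nu}.$$
Set $\rho:=\omega_1+\cdots+\omega_r$. The complement of the big cell is the zero locus of the function in $V_\rho$ which corresponds to the polynomial $1$. Hence every polynomial belongs to $V_{e\rho}$ for some $e$, and then to all $V_\lambda$ with $\lmin\geq e$.
\end{para}

\begin{para}{\bf Notation:}
Until the end of Section \ref{Sec:Rings} we fix an odd prime $p$ and take $V_\lambda$ over $\IQ_p$. We set $\cG:=G(\IZ_p)$, and write $H_m$ for the kernel of $\cG\to G(\IZ/p^m\IZ)$. We suppose that all geometric points of the centre of $G_{\IQ_p}$ are rational. They form a finite subgroup $Z$ of $\cG$. For a character $\chi$ of $Z$ we put $e_\chi:=(\#Z)^{-1}\sum_z\chi(z)^{-1}z$.

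We fix an integer $n\geq2$, which will be specified in \ref{Par:ChoiceN}, and set
$$H:=H_n\qquad\text{and}\qquad\Lambda:=\IZ_p[[H]].$$
The group $H$ is a uniform pro--$p$ group. So it is torsion free, and $\Lambda$ is a noetherian domain (\cite{DDMS}, Chapters 4 and 7). Elements of $\IZ_p[[\cG]][1/p]$ are bounded $\IQ_p$--valued measures on $\cG$, and they act on $V_\lambda$ by
$$(af)(x)=\int f(xg)\,da(g).$$
If $V\neq0$ is a finite dimensional module over an algebra, $a$ is an element of that algebra and $A$ is a $k\times l$ matrix over it, we write
$$\nul_V(a):=\frac{\dim\ker(a:V\to V)}{\dim V}\qquad\text{and}\qquad\rk_V(A):=\frac{\operatorname{rank}(A:V^l\to V^k)}{\dim V}.$$
\end{para}

\begin{para}\label{Par:Generic}
Let $\IZ_p\langle t\rangle$ be the $p$--adic completion of $\IZ_p[t]$, and let $\Omega\supseteq\IZ_p\langle t\rangle$ be the completion of $\IQ_p(t)$ for the Gauss norm $\|\cdot\|$. The element $x:=u(t)$ of $G(\cO_\Omega)$ maps to the generic point of the flag variety $B\backslash G$ over $\IQ_p$. An element of $G(\IQ_p)$ which fixes the point $Bx\in(B\backslash G)(\Omega)$ therefore acts trivially on $B\backslash G$, and is central. So the orbit map
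$$\cG/Z\longrightarrow(B\backslash G)(\Omega),\qquad g\longmapsto Bxg$$
is injective. We shall combine this with Kaplansky's version of the Stone--Weierstrass theorem (\cite{Kap50}): \emph{every continuous $\Omega$--valued function on a compact subset of $\Omega^N$ is a uniform limit of polynomials.}
\end{para}

\begin{para}\label{Par:DiffOp}
For $g\in H$ the element $u(t)g$ of $G(\IZ_p\langle t\rangle)$ is congruent to $u(t)$ modulo $p^n$. It thus lies in the big cell, and we can write
$$u(t)g=b_g\,u(t+\varphi_g)$$
with $b_g\in B(\IZ_p\langle t\rangle)$ congruent to $1$ modulo $p^n$ and $\varphi_g\in p^n\IZ_p\langle t\rangle^N$. Both depend continuously on $g$. Since $\omega_i(b_g)\equiv1$ modulo $p^n$, the expression $\lambda(b_g)=\prod\omega_i(b_g)^{\lambda_i}$ makes sense for all $\lambda\in\IZ_p^r$, and is continuous in $(\lambda,g)$.

For $a\in\Lambda$, $\lambda\in\IZ_p^r$ and a polynomial $f$, Taylor's formula gives
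\begin{equation}\label{Eq:Taylor}
\int_H\lambda(b_g)f(t+\varphi_g)\,da(g)=\sum_{\beta\in\mathbb N^N}c_\beta(\lambda)\,\partial^\beta f,\qquad c_\beta(\lambda):=\int_H\lambda(b_g)\frac{\varphi_g^\beta}{\beta!}\,da(g).
\end{equation}
If $\lambda$ is dominant and $f\in V_\lambda$, the left hand side is $af$. The coefficients $c_\beta(\lambda)$ lie in $\IZ_p\langle t\rangle$ and are continuous in $\lambda$. Because $n\geq2$, they satisfy
\begin{equation}\label{Eq:Decay}
\|c_\beta(\lambda)\|\leq p^{-|\beta|}.
\end{equation}
The next proposition is a form of the theorem of Ardakov and Wadsley that Verma modules are faithful over Iwasawa algebras (\cite{AW14}), on which Fu's work relies as well. We give a direct proof.
\end{para}

\begin{prop}\label{Pro:Nonzero}
For every nonzero $a\in\Lambda$ there is an integer $m_0\geq0$ such that $\max_\beta\|c_\beta(\lambda)\|\geq p^{-m_0}$ for all $\lambda\in\IZ_p^r$.
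\end{prop}

\begin{proof}
By continuity of the $c_\beta$ and compactness of $\IZ_p^r$, we only have to exclude that all $c_\beta(\lambda)$ vanish for some $\lambda$. If they do, then the left hand side of \eqref{Eq:Taylor} is zero for every monomial $f$. By linearity it is then zero for every polynomial $f$ in $N$ variables with coefficients in $\Omega$.

The map $g\mapsto t+\varphi_g$ from $H$ to $\Omega^N$ is continuous, and it is injective by \ref{Par:Generic} because $H\cap Z=1$. So it is a homeomorphism onto a compact set. By Kaplansky's theorem, $\int\lambda(b_g)\psi(g)\,da(g)=0$ for every continuous function $\psi:H\to\Omega$. As $\lambda(b_g)$ is nowhere zero, this forces $a=0$.
\end{proof}

\begin{prop}\label{Pro:Faithful}
Let $\chi$ be a character of $Z$ and let $a$ be a nonzero element of $e_\chi\IZ_p[[\cG]][1/p]$. Then $aV_\lambda\neq0$ for all $\lambda$ with $\chi_\lambda=\chi$ and $\lmin$ sufficiently large.
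\end{prop}

\begin{proof}
Scale $a$ so that its values on compact open sets lie in $\IZ_p$, but not all in $p\IZ_p$. There is then a coset $Y$ of some $H_m$, $m\geq1$, such that $a(Y)$ is a unit. The translates $zY$ for $z\in Z$ are pairwise disjoint.

The residue field of $\Omega$ is infinite, so the points of $G$ over this field are Zariski dense, and they lift to $\cO_\Omega$ by smoothness. Since $G(\IF_p)$ is finite, we can therefore find $\gamma\in G(\cO_\Omega)$ such that the reduction of $xg\gamma$ lies in the big cell for every $g\in\cG$. Write
$$xg\gamma=b(g)\,u(\tau(g))\qquad\text{with }b(g)\in B(\cO_\Omega),\quad\tau(g)\in\cO_\Omega^N.$$
By \ref{Par:Generic}, $\tau$ induces a continuous injection $\cG/Z\to\Omega^N$. Kaplansky's theorem provides a polynomial $f$ over $\Omega$ such that $f\circ\tau$ differs from the characteristic function of $ZY$ by less than $\|\#Z\|$, uniformly on $\cG$.

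Suppose that $\chi_\lambda=\chi$ and that $\lmin$ is so large that $f\in V_\lambda\otimes\Omega$. The value at $x$ of the vector $a\gamma f\in V_\lambda\otimes\Omega$ is
$$\int_\cG\lambda(b(g))f(\tau(g))\,da(g).$$
We have $za=\chi(z)a$ and $\lambda(b(zg))=\chi(z)\lambda(b(g))$ for $z\in Z$. So, up to an error of norm less than $\|\#Z\|$, this value is
$$\int_{ZY}\lambda(b(g))\,da(g)=\#Z\int_Y\lambda(b(g))\,da(g).$$
On $Y$ the function $\lambda(b(g))$ is congruent modulo $p$ to a constant unit, so the last integral is a unit. Hence $a\gamma f\neq0$.
\end{proof}

%=====================================================================
\section{Differential equations}
%=====================================================================

The aim of this section is the following estimate, which is responsible for the sharp error term.

\begin{prop}\label{Pro:Regular}
For every nonzero $a\in\Lambda$ there is a constant $C$ such that $\nul_{V_\lambda}(a)\leq C/(1+\lmin)$ for all dominant weights $\lambda$.
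\end{prop}

We deduce it from a uniqueness statement for a Cauchy problem. The proof of the latter is a division argument of Weierstrass type. For division theorems for $p$--adic differential operators in one variable, see \cite{Gar95}.

\begin{klem}\label{Lem:Cauchy}
Let $E=\sum c_\beta\partial^\beta$ be a differential operator whose coefficients $c_\beta\in\IZ_p\langle t\rangle$ tend to zero. Suppose that its reduction modulo $p$ is nonzero, and let $m$ be the largest value of $|\beta|$ for which $c_\beta\not\equiv0$. There exist a finite extension $F$ of $\IQ_p$ and a polynomial $y\in F[t]$ of degree one such that $E$ is injective on $y^mF[t]$.
\end{klem}

\begin{proof}
The symbol $\sigma(t,\xi):=\sum_{|\beta|=m}\overline c_\beta(t)\xi^\beta$ is a nonzero polynomial over $\IF_p$. Choose a finite unramified extension $F$ whose residue field $\IF$ contains a point $(t^0,\xi^0)$ with $\xi^0\neq0$ and $\sigma(t^0,\xi^0)\neq0$. After an affine change of coordinates over $\cO_F$ we have $t^0=0$ and $\xi^0=(1,0,\ldots,0)$. Then
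$$E\equiv c\,\partial_1^m+(\text{terms of degree less than $m$ in }\partial_1)\pmod p$$
for a polynomial $c\in\cO_F[t]$ such that $c(0)$ is a unit. We show that $y=t_1$ has the required property.

Let $\mathcal A$ be the $p$--adic completion of $\cO_F[t,1/c]$. Its elements can be evaluated at all points of $p\cO_F^N$. Let $\mathcal D$ be the ring of operators $\sum d_\beta\partial^\beta$ with $d_\beta\in\mathcal A$ tending to zero. It is $p$--adically complete and acts on $\mathcal A$. Write $\mathcal D_{<m}$ for the closed subgroup of those operators in which only $\beta$ with $\beta_1<m$ occur.

The ring $\mathcal D/p\mathcal D$ is a skew polynomial ring in $\partial_1$, over the subring generated by $\IF[t,1/\overline c]$ and $\partial_2,\ldots,\partial_N$. In it, $E$ has degree $m$ and an invertible leading coefficient. Euclidean division gives $\mathcal D=\mathcal DE+\mathcal D_{<m}+p\mathcal D$, and by successive approximation we obtain
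$$\mathcal D=\mathcal DE+\mathcal D_{<m}.$$

Now let $f\in t_1^m\cO_F[t]$ satisfy $Ef=0$. For any $k\geq0$ write $\partial_1^k=QE+S$ with $S\in\mathcal D_{<m}$, so that $\partial_1^kf=Sf$. For $\beta_1<m$ the polynomial $\partial^\beta f$ is divisible by $t_1$. Hence $Sf$ vanishes at all points of $p\cO_F^N$ with $t_1=0$. These points are Zariski dense in the hyperplane $t_1=0$. So all the polynomials $\partial_1^kf$ vanish on this hyperplane, and $f=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pro:Regular}]
Let $m_0$ be as in Proposition \ref{Pro:Nonzero}, and choose $e$ such that $V_{e\rho}$ contains all polynomials of degree at most $m_0$. We may suppose $\lmin\geq e$, since $\nul_{V_\lambda}(a)\leq1$ in any case.

Divide the operator $\sum c_\beta(\lambda)\partial^\beta$ by the largest power of $p$ which divides all its coefficients. If $c_\beta(\lambda)$ has maximal norm, then $|\beta|\leq m_0$ by \eqref{Eq:Decay}. So Lemma \ref{Lem:Cauchy} applies with some $m\leq m_0$. It yields $F$ and $y$, depending on $\lambda$, such that $a$ is injective on the subspace
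$$y^{m_0}\cdot(V_{\lambda-e\rho}\otimes F)\subseteq V_\lambda\otimes F.$$
For every positive root $\alpha$ we have $\langle\lambda+\rho,\alpha^\vee\rangle\geq(1+\lmin)\langle\rho,\alpha^\vee\rangle$. Weyl's dimension formula now gives
$$\nul_{V_\lambda}(a)\leq1-\frac{\dim V_{\lambda-e\rho}}{\dim V_\lambda}=1-\prod_{\alpha>0}\bigg(1-\frac{e\langle\rho,\alpha^\vee\rangle}{\langle\lambda+\rho,\alpha^\vee\rangle}\bigg)\leq\frac{Ne}{1+\lmin}.\qedhere$$
\end{proof}

%=====================================================================
\section{Singular weights}
%=====================================================================

We now drop the requirement that all coordinates of $\lambda$ be large, and prove:

\begin{prop}\label{Pro:Singular}
For every nonzero $a\in\Lambda$ there is a constant $C$ such that $\nul_{V_\lambda}(a)\leq C(1+|\lambda|)^{-1/d}$ for all dominant weights $\lambda$.
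\end{prop}

The idea of comparing a lattice in $V_\lambda$ modulo $p$ with a permutation module is due to Marshall (\cite{Mar12}). We take the permutation module from a partial flag variety over an extension of $\IQ_p$, so that the stabilisers are small and the following estimate applies. It is essentially Harris's (\cite{Har79}).

\begin{lem}\label{Lem:Harris}
Let $a\in\Lambda$ be nonzero modulo $p$. There is a constant $C$ with the following property. If $H$ acts continuously on a nonempty finite set $Y$ with all stabilisers contained in $H_m$, then the space $M$ of functions from $Y$ to a finite field of characteristic $p$ satisfies $\nul_M(a)\leq Cp^{-m}$.
\end{lem}

\begin{proof}
We may suppose that $m\geq n$ and that the field is $\IF_p$. The functions on each orbit form a module induced from $H_m$. A finite $\IF_p$--representation of the pro--$p$ group $H_m$ has a filtration with trivial quotients. Therefore $M$ has a filtration whose quotients are isomorphic to $\IF_p[H/H_m]$, and it suffices to treat this module.

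Set $D:=\dim G$ and $l:=p^{m-n}$. For the filtration by powers of the augmentation ideal, the graded ring of $\IF_p[[H]]$ is a polynomial ring $\IF_p[b_1,\ldots,b_D]$ (\cite{DDMS}, Theorem 7.24). That of $\IF_p[H/H_m]$ is its quotient by $b_1^l,\ldots,b_D^l$. Let $b^\beta$ be the lexicographically leading monomial of the initial form of $a$. The dimension of the cokernel of $a$, which equals that of its kernel, is at most
$$\dim\IF_p[b_1,\ldots,b_D]/(b_1^l,\ldots,b_D^l,b^\beta)\leq|\beta|\,l^{D-1}.$$
It remains to divide by $\#(H/H_m)=l^D$.
\end{proof}

\begin{para}\label{Par:Parabolic}
In this section $F$ is the unramified extension of $\IQ_p$ of degree $d$, and $q:=p^d$. Select one simple root in each simple factor of $G$. Let $P\supseteq B$ be the parabolic subgroup whose Levi factor $L$ has the remaining simple roots as its simple roots. Let $\Psi$ be the set of positive roots which are not roots of $L$, and let $U'\subseteq U$ be the corresponding unipotent group. We parametrise it as before by $t\mapsto u(t)$, now with $t=(t_\alpha)_{\alpha\in\Psi}$. The product $PU'$ is open in $G$. We write $\fg$ and $\fp$ for the Lie algebras of $G$ and $P$.

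As in \ref{Par:DiffOp}, for $t\in\cO_F^\Psi$ and $g\in H$ we have a unique decomposition
\begin{equation}\label{Eq:Action}
u(t)g=b(t,g)\,u(t\cdot g)
\end{equation}
with $b(t,g)\in P(\cO_F)$. Here $b(t,g)\equiv1$ and $t\cdot g\equiv t$ modulo $p^n$. This defines a right action of $H$ on $\cO_F^\Psi$. Each $g$ acts by power series with integral coefficients, separately on the blocks of coordinates belonging to the various simple factors.
\end{para}

\begin{lem}\label{Lem:Point}
There exist $t^0\in\cO_F^\Psi$ and an integer $c\geq1$ such that
$$\Ad(u(t^0))\eta\notin\fp(\cO_F)+p^c\fg(\cO_F)\qquad\text{for all }\eta\in\fg(\IZ_p)\setminus p\fg(\IZ_p).$$
\end{lem}

\begin{proof}
Over $\overline\IQ_p$, the intersection of the subalgebras $\Ad(u)^{-1}\fp$ for $u\in U'$ is the intersection of all conjugates of $\fp$, because $PU'$ is dense. It is an ideal containing no simple factor of $\fg$, so it is zero. In each simple factor, at most $d$ of these subalgebras are needed to reach zero. Hence the tuples $(u_1,\ldots,u_d)$ with $\bigcap\Ad(u_i)^{-1}\fp=0$ form a nonempty Zariski open subset of $(U')^d$.

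The tuples consisting of the $d$ Galois conjugates of a point of $U'(\cO_F)$ are Zariski dense in $(U')^d$. Choose $u(t^0)$ whose tuple lies in our open set. If $\eta\in\fg(\IQ_p)$ belongs to $\Ad(u(t^0))^{-1}\fp$, then it belongs to all Galois conjugates of this subalgebra, and so $\eta=0$. The existence of $c$ follows from the compactness of $\fg(\IZ_p)\setminus p\fg(\IZ_p)$.
\end{proof}

\begin{para}\label{Par:ChoiceN}
There are only finitely many choices for $P$. We take the integer $n\geq2$ which defines $H$ to be at least as large as all the resulting constants $c$. Given $P$, let $X$ be the ball $t^0+p^n\cO_F^\Psi$. It is stable under $H$.
\end{para}

\begin{lem}\label{Lem:Free}
If $t\in X$ and $g\in H$ satisfy $t\cdot g\equiv t$ modulo $p^{n+m}$, then $g\in H_m$.
\end{lem}

\begin{proof}
Otherwise $g\in H_s\setminus H_{s+1}$ for some $s$ with $n\leq s<m$. Under the isomorphism $H_s/H_{s+n}\cong\fg(\IZ/p^n\IZ)$, the element $g$ corresponds to some $\eta$ which is nonzero modulo $p$. By \eqref{Eq:Action}, $u(t)gu(t)^{-1}$ belongs to $P$ modulo $p^{s+n}$. So $\Ad(u(t))\eta$ belongs to $\fp$ modulo $p^n$. Since $t\equiv t^0$ modulo $p^n$, this contradicts Lemma \ref{Lem:Point}.
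\end{proof}

\begin{lem}\label{Lem:IntegerValued}
Let $f$ be a polynomial in one variable over $F$, of degree less than $q^m$, with $f(\cO_F)\subseteq\cO_F$. Then $f$ modulo $p$ is constant on the cosets of $p^m\cO_F$.
\end{lem}

\begin{proof}
Let $\Sigma$ be a set of representatives for $\cO_F/p^m\cO_F$. Then $f=\sum_{s\in\Sigma}f(s)\ell_s$, where
$$\ell_s(z)=\prod_{s'\neq s}\frac{z-s'}{s-s'}.$$
The valuation of the denominator $\prod_{s'\neq s}(s-s')$ does not depend on $s$. Let $z\equiv s_0$ modulo $p^m$ with $s_0\in\Sigma$. Each factor of $\ell_{s_0}(z)$ is congruent to $1$ modulo $p$. For $s\neq s_0$, the quotient $\ell_s(z)/\ell_{s_0}(z)$ is a unit times $(z-s_0)/(z-s)$, hence divisible by $p$. Thus $f(z)\equiv f(s_0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pro:Singular}]
We may suppose that $a$ is nonzero modulo $p$ and that $|\lambda|\geq1$. In each factor $G_j$ select a simple root at which $\lambda$ has its largest coordinate $k_j$, and form $P$, $\Psi$ and $X$ accordingly. For a root $\alpha$ of $G_j$ write $k_\alpha:=k_j$.

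Set $V:=V_\lambda\otimes F$, and let $\pi:V\to W$ be the projection onto the coinvariants of the unipotent radical of $P$. The space $W$ is the irreducible representation of $L$ of highest weight $\lambda$. Every positive coroot has height at most $d$, and the coroot of an element of $\Psi$ involves a selected simple coroot. So Weyl's formula for $G$ and for $L$ gives
\begin{equation}\label{Eq:Dim}
\frac{\dim V}{\dim W}=\prod_{\alpha\in\Psi}\frac{\langle\lambda+\rho,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle}\geq\prod_{\alpha\in\Psi}\frac{k_\alpha}d.
\end{equation}

With $v\in V$ we associate the $W$--valued polynomial $\phi_v(t):=\pi(u(t)v)$. The map $v\mapsto\phi_v$ is injective, because $PU'$ is dense in $G$ and $V$ is irreducible. Every weight $\mu$ of $V$ satisfies $|\langle\mu,\alpha^\vee\rangle|\leq dk_\alpha$, so $\phi_v$ has degree at most $dk_\alpha$ in $t_\alpha$. By \eqref{Eq:Action},
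$$\phi_{gv}(t)=b(t,g)\,\phi_v(t\cdot g)\qquad\text{for }g\in H,\ t\in X.$$

Choose a lattice in $V$ on which the group scheme $G$ over $\cO_F$ acts, and let $W_0$ be its image in $W$. The elements $b(t,g)$ preserve $W_0$ and act trivially on $\overline W:=W_0/pW_0$. Since $X$ is compact and Zariski dense,
$$V_0:=\{v\in V\mid\phi_v(X)\subseteq W_0\}$$
is a lattice in $V$. It is stable under $H$, and $V_0/pV_0$ embeds $H$--equivariantly into the space of functions $X\to\overline W$, where $H$ acts through $X$ only.

Let $m_\alpha$ be the least integer with $q^{m_\alpha}>dk_\alpha$, and let $m$ be the smallest of the $m_\alpha$. Let $Y$ be the finite quotient of $X$ obtained by reducing each coordinate $t_\alpha$ modulo $p^{n+m_\alpha}$. As $m_\alpha$ depends only on the simple factor containing $\alpha$, the group $H$ acts on $Y$. By Lemma \ref{Lem:Free} the stabilisers lie in $H_m$.

Apply Lemma \ref{Lem:IntegerValued} to the variables $(t_\alpha-t^0_\alpha)/p^n$, one at a time. It shows that $V_0/pV_0$ is contained in the space $M$ of functions $Y\to\overline W$. By \eqref{Eq:Dim},
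$$\dim M=\dim W\prod_{\alpha\in\Psi}q^{m_\alpha}\leq\dim W\prod_{\alpha\in\Psi}qdk_\alpha\leq(qd^2)^N\dim V.$$
The dimension of a kernel can only increase under reduction modulo $p$. Lemma \ref{Lem:Harris} therefore gives
$$\dim\ker(a|V)\leq\dim\ker(a|M)\leq Cp^{-m}(qd^2)^N\dim V.$$
Finally $p^{dm}=q^m\geq1+|\lambda|$, which proves the proposition.
\end{proof}

%=====================================================================
\section{Some ring theory}\label{Sec:Rings}
%=====================================================================

So far we have dealt with single elements of $\Lambda$. We now pass to matrices, and from $H$ to $\cG$. The use of quotient rings of Iwasawa algebras for this purpose goes back to Farkas and Linnell (\cite{FL06}), compare also \cite{GJ24}.

\begin{para}\label{Par:Ore}
Fix a character $\chi$ of $Z$ and set $R:=e_\chi\IZ_p[[\cG]][1/p]$. The ring $\IZ_p[[\cG]]$ is a crossed product of the noetherian domain $\Lambda$ with the finite group $\cG/H$. Hence $\Lambda\setminus\{0\}$ is a left and right Ore set of regular elements in it. The localisation is a crossed product of the skew field of fractions of $\Lambda$ with $\cG/H$, and so is artinian. Let $Q\supseteq R$ be the direct factor of this localisation cut out by $e_\chi$. We let $s\in\Lambda$ stand for $e_\chi s$ when we compute in $Q$.
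\end{para}

\begin{lem}\label{Lem:Simple}
The ring $Q$ is a matrix ring over a skew field.
\end{lem}

\begin{proof}
Let $I$ and $J$ be nonzero ideals of $R$. Every character of $Z$ is the restriction of a weight, and $2\rho$ is trivial on $Z$. So there are weights $\lambda$ with $\chi_\lambda=\chi$ and $\lmin$ as large as we like. By Proposition \ref{Pro:Faithful} we can choose one for which $IV_\lambda$ and $JV_\lambda$ are both nonzero. The $R$--module $V_\lambda$ is simple because $\cG$ is Zariski dense in $G$. Hence $IJV_\lambda=V_\lambda$, and $IJ\neq0$.

So $R$ is a prime ring. Every nonzero ideal of $Q$ meets $R$ nontrivially, so $Q$ is prime too. A prime artinian ring is a matrix ring over a skew field.
\end{proof}

\begin{prop}\label{Pro:Reduction}
Let $A$ be a $k\times l$ matrix over $R$. There exist a rational number $\theta$ and a nonzero $s\in\Lambda$ such that
$$|\rk_V(A)-\theta|\leq(k+l)\nul_V(s)$$
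for every nonzero $R$--module $V$ of finite dimension over $\IQ_p$.
\end{prop}

\begin{proof}
Write $Q\cong M_h(\Delta)$ with $\Delta$ a skew field. Let $w\leq kh$ be the rank of $A$ as a $kh\times lh$ matrix over $\Delta$, and set $\theta:=w/h$. The block diagonal matrix $A'$ made of $h$ copies of $A$ has rank $wh$ over $\Delta$, as does the identity matrix $I_w$ over $Q$. Consequently there are matrices $X_1,\ldots,X_4$ over $Q$ with
$$X_1A'X_2=I_w\qquad\text{and}\qquad A'=X_3X_4,$$
where $X_3$ has $w$ columns. Choose nonzero $s_1,\ldots,s_4\in\Lambda$ such that $s_1X_1$, $X_2s_2$, $s_3X_3$ and $X_4s_4$ have entries in $R$. Set $s:=s_1s_2s_3s_4$ and $\delta:=\nul_V(s)$. Then $\nul_V$ of any factor of $s$ is at most $\delta$.

The identity $(s_1X_1)A'(X_2s_2)=s_1s_2I_w$ holds over $R$, and shows that
$$h\rk_V(A)\geq w(1-\delta)\geq w-hk\delta.$$
The identity $s_3A's_4=(s_3X_3)(X_4s_4)$ shows that $\rk_V(s_3A's_4)\leq w$, whence
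$$h\rk_V(A)\leq w+hk\delta+hl\delta.$$
Dividing by $h$ gives the assertion.
\end{proof}

%=====================================================================
\section{Proof of the Main Theorem}
%=====================================================================

We return to complex coefficients. The dimension of a cohomology group is determined by the ranks of two matrices over the group ring, so we first prove an approximation theorem for such ranks. The previous sections supply the rate of convergence. What remains is to identify the limit $\theta$, and we do this by applying Proposition \ref{Pro:Reduction} also to the regular representations of congruence quotients.

\begin{defn}\label{Def:L2}
Let $\Gamma$ be a subgroup of $G(\IC)$ and let $\chi$ be a character of $Z$. For a matrix $A$ over $\IC[\Gamma]$ we set
$$\rk^{(2)}_\chi(A):=\#Z\cdot\rk^{(2)}_{\Gamma Z}(e_\chi A),$$
where $\rk^{(2)}_{\Gamma Z}$ is the von Neumann rank for the group $\Gamma Z$. This number does not change if $\Gamma$ is replaced by any other group containing the support of $A$. Likewise, $b_i^{(2)}(\Gamma,\chi)$ is $\#Z$ times the von Neumann dimension over $\Gamma Z$ of the $i$--th reduced cohomology of $\Gamma$ with coefficients in $e_\chi\ell^2(\Gamma Z)$. If $\Gamma\cap Z$ is trivial, then $e_\chi\ell^2(\Gamma Z)\cong\ell^2(\Gamma)$, and these are the usual von Neumann rank and the usual $\ell^2$--Betti number of $\Gamma$.
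\end{defn}

\begin{para}\label{Par:Tools}
We need two known theorems.

{\bf (a)} Cassels's embedding theorem (\cite{Cas76}): Given finitely many nonzero elements of a finitely generated field of characteristic zero, there are infinitely many primes $p$ for which the field has an embedding into $\IQ_p$ sending these elements to units.

{\bf (b)} L\"uck's approximation theorem (\cite{Luc94}), for complex coefficients due to Jaikin-Zapirain (\cite{JZ19}): Let $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ be normal subgroups of finite index, with trivial intersection, in a finitely generated group $\Gamma$. For every matrix $A$ over $\IC[\Gamma]$, the numbers $\rk_{\IC[\Gamma/\Gamma_m]}(A)$ converge to $\rk^{(2)}_\Gamma(A)$.
\end{para}

\begin{thm}\label{Thm:Rank}
For every matrix $A$ over the group ring $\IC[G(\IC)]$ there is a constant $C$ such that for all dominant weights $\lambda$
$$\big|\rk_{V_\lambda}(A)-\rk^{(2)}_{\chi_\lambda}(A)\big|\leq C\,\varepsilon(\lambda).$$
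\end{thm}

\begin{proof}
As $Z$ has finitely many characters, we may fix one of them, $\chi$, and consider only weights with $\chi_\lambda=\chi$. Let $\Gamma$ be the group generated by $Z$ and the support of $A$.

Consider the finite set of complex numbers consisting of the coordinates of these generators and of their inverses, the coefficients occurring in $A$, and the values of $\chi$. Apply \ref{Par:Tools}.a to its nonzero members and the field they generate. We obtain an odd prime $p$ and an embedding of $\Gamma$ into $\cG=G(\IZ_p)$. It carries $Z$ onto the full centre, and makes $A$ a matrix over $\IQ_p[\Gamma]$. The representations $V_\lambda$, and the permutation representations of $\Gamma$, are defined over $\IQ$. So the ranks of $A$ and $e_\chi A$ on them are the same over $\IC$ and over $\IQ_p$.

Let $\theta$ and $s$ be given by Proposition \ref{Pro:Reduction} for the matrix $e_\chi A$ over $R$. Propositions \ref{Pro:Regular} and \ref{Pro:Singular}, applied to $s$, show that
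$$|\rk_{V_\lambda}(A)-\theta|\leq C\,\varepsilon(\lambda).$$

To compute $\theta$, consider for $m\geq n$ the $R$--module $T_m:=e_\chi\IQ_p[\cG/H_m]$. The group $Z$ injects into $\cG/H_m$, so $T_m$ is a direct summand of $\IQ_p[\cG/H_m]$ of relative dimension $1/\#Z$. By Lemma \ref{Lem:Harris}, applied to a scalar multiple of $s$ and to the $H$--set $\cG/H_m$, the numbers $\nul_{T_m}(s)$ tend to zero. Hence $\rk_{T_m}(A)$ tends to $\theta$.

On the other hand, set $\Gamma_m:=\Gamma\cap H_m$. As a $\Gamma$--module, $\IQ_p[\cG/H_m]$ is a direct sum of copies of $\IQ_p[\Gamma/\Gamma_m]$. Therefore
$$\rk_{T_m}(A)=\#Z\cdot\rk_{\IC[\Gamma/\Gamma_m]}(e_\chi A),$$
and by \ref{Par:Tools}.b this tends to $\rk^{(2)}_\chi(A)$. So $\theta=\rk^{(2)}_\chi(A)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Choose a free resolution of the trivial $\IC[\Gamma]$--module whose terms have finite ranks $n_j$ in degrees $j\leq i+1$, and put $n_{-1}:=0$. There are matrices $A$ and $A'$ over $\IC[\Gamma]$ such that, for every $\IC[\Gamma]$--module $V$, the group $H^i(\Gamma,V)$ is the homology of
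$$V^{n_{i-1}}\xrightarrow{\ A\ }V^{n_i}\xrightarrow{\ A'\ }V^{n_{i+1}}.$$
Taking $V=V_\lambda$ and $V=e_\chi\ell^2(\Gamma Z)$ we find
\begin{align*}
\dim H^i(\Gamma,V_\lambda)/\dim V_\lambda&=n_i-\rk_{V_\lambda}(A)-\rk_{V_\lambda}(A'),\\
b_i^{(2)}(\Gamma,\chi)&=n_i-\rk^{(2)}_\chi(A)-\rk^{(2)}_\chi(A').
\end{align*}
Now apply Theorem \ref{Thm:Rank} to $A$ and to $A'$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Restriction to a subgroup of finite index is injective on cohomology with complex coefficients, so we may suppose that $\Gamma$ is torsion free. It then has a finite classifying space (\cite{BS73}). The $\ell^2$--Betti numbers of all lattices in $\mathbf G(\IR)$ are proportional to each other (\cite{Gab02}). For cocompact lattices they vanish, except in degree $\frac12\dim X$ in the presence of a discrete series (\cite{Bor85}). Under our hypotheses we thus have $b_i^{(2)}(\Gamma)=0$, and the Main Theorem gives the result.
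\end{proof}

\begin{rem}
The exponent of $\lmin$ in the Main Theorem cannot be improved, for any $G$. Let $\Gamma$ be the infinite cyclic group generated by a root element $x_\alpha(1)$, so that $b_0^{(2)}(\Gamma)=0$. The Jordan blocks of $x_\alpha(1)$ on $V_{k\rho}$ have size at most $dk+1$, and hence
$$\dim H^0(\Gamma,V_{k\rho})\geq\frac{\dim V_{k\rho}}{dk+1}.$$
The same example, placed in a simple factor $G_j$, shows that there is no approximation theorem along sequences of weights for which $k_j$ stays bounded. So $|\lambda|\to\infty$ is exactly the condition under which the error tends to zero for all $\Gamma$.
\end{rem}

\begin{rem}
Propositions \ref{Pro:Regular}, \ref{Pro:Singular} and \ref{Pro:Reduction} concern arbitrary measures, not only those of finite support. Applied to a presentation of a finitely generated $R$--module $M$, they show that
$$\dim\Hom_R(M,V_\lambda)=\big(\theta_M+O(\varepsilon(\lambda))\big)\dim V_\lambda$$
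for all $\lambda$ with $\chi_\lambda=\chi$, where $\theta_M$ is a rational number depending only on $M$.
\end{rem}

\vspace{3mm}
\noindent{\bf Question 1.}
We do not claim that the exponent $1/d$ for singular weights is optimal. Does the Main Theorem hold with $1/(1+|\lambda|)$ in place of $\varepsilon(\lambda)$?

\vspace{3mm}
\noindent{\bf Question 2.}
The integer $m_0$ of Proposition \ref{Pro:Nonzero} comes from a compactness argument. Can the constant in Theorem \ref{Thm:Rank} be bounded in terms of $G$, the size of the matrix and the cardinality of its support alone?

\end{document}
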